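\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathrm d}
\newcommand{\ti}{\widetilde}
\DeclareMathOperator{\Var}{Var}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{asmp}{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{exm}{Example}

\begin{document}

\title{Uniqueness of Gibbs States for One-Dimensional Riesz Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider infinitely many particles on the line which repel each other with a force proportional to $r^{-s-1}$, where $r$ is the distance and $s>-1$. We prove that at every positive temperature and every density this gas has exactly one translation-invariant Gibbs state. No bound on the energy is assumed. For $s>0$, every tempered Gibbs state is a mixture of these states. For $s>1$, the Gibbs state is unique at every activity, which settles the question of phase coexistence in the range $1<s\le2$. We also identify the limits of periodic and confined gases. The proofs extend the comparison of gap processes, used by Sarantsev for competing Brownian particles, to forces of infinite range.
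\end{abstract}

\maketitle

\section{Introduction}

Fix an exponent $s>-1$ and an inverse temperature $\beta>0$. Take particles on the real line, any two of which, at distance $r$, have energy $V(r)$ and repel each other with force $f(r)$:
\begin{equation}\label{eq:V}
V(r)=\begin{cases}\beta s^{-1}r^{-s},& s\ne0,\\ -\beta\log r,& s=0,\end{cases}
\qquad f(r)=-V'(r)=\beta r^{-s-1}.
\end{equation}
This system is the one-dimensional {\it Riesz gas}. A {\it Gibbs state} is a law of an infinite configuration under which the particles in any bounded interval, given all the others, have the Boltzmann distribution. These conditions are the {\it DLR equations}; Definitions~\ref{def:gibbs} and~\ref{def:gc} make them precise. We call a law {\it stationary} if it is invariant under translations of the line. The survey \cite{Lewin} describes the model and its open problems. The basic questions are as follows.

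\medskip

(a) Is there only one stationary Gibbs state with a given density?

(b) Are there Gibbs states which are not stationary?

(c) If $s>1$, so that the activity is defined, does it determine the Gibbs state?

(d) Do finite gases converge, and does the limit depend on how they are confined?

\medskip

What is known depends on the exponent.

\medskip

For $s>2$, two half-lines interact with finite energy, and there is no phase transition \cite{Papangelou}. For $1<s\le2$ this energy is infinite. Ferromagnetic chains with the same decay do have a phase transition \cite{Dyson, FS}, so decay alone cannot give uniqueness. Arguments of Mermin--Wagner type \cite{FP} exclude a crystal, but they do not exclude the coexistence of two fluids.

For $0<s<1$, Dereudre and Vasseur \cite{DV} showed that limit points of the periodic gas are Gibbs states, and Boursier \cite{Boursier} proved that the periodic gas converges. These results do not say whether other Gibbs states exist.

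For $s=0$, the process $\mathrm{Sine}_\beta$ is a Gibbs state \cite{DHLM} and the only minimizer of the free energy \cite{EHL}. Assiotis \cite{Assiotis} recently proved uniqueness for its DLR equations. Our argument includes $s=0$, but we claim no novelty in this case.

For $-1<s<0$, simulations by Lelotte \cite{Lelotte} suggested fluid, quasi-solid and solid phases. Pei \cite{Pei} proved uniform displacement bounds for the periodic gas and the Gibbs property of its limit points. Section 7 of \cite{Pei} asks whether the periodic gas and the gas on an interval with a neutralizing background have the same stationary limits.

\medskip

To our knowledge, uniqueness was open for all $s\in(-1,0)\cup(0,2]$. We obtain the following answers, for every $\beta>0$.

\medskip

(a) Yes, for all $s>-1$. Moreover, the gaps between consecutive particles decrease stochastically with the density. See Theorems~\ref{thm:order} and~\ref{thm:unique}.

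\smallskip

(b) For $s>0$ there are none among tempered states, by Theorem~\ref{thm:all}. For $s<0$ the only stationary state with a given density is a mixture of periodic states, by Proposition~\ref{prop:phase}.

\smallskip

(c) Yes, by Theorem~\ref{thm:gc} below.

\smallskip

(d) The periodic gas converges for all $s>-1$. For $-1<s<1$, confined gases have the same local limits after averaging over the location, which answers the question from \cite{Pei}. In a harmonic trap, the gaps at any single bulk rank converge. See Theorems~\ref{thm:per}, \ref{thm:conf} and~\ref{thm:harm}.

\medskip

We do not classify the non-stationary states for $s\le0$. Here is the result which takes the least notation to state.

\begin{thm}\label{thm:gc}
Let $s>1$. For every $\beta>0$ and every activity $\lambda>0$, the Riesz gas on the line has exactly one grand canonical Gibbs state.
\end{thm}

The main idea comes from Sarantsev's study of infinite systems of competing Brownian particles \cite{S17}, which rests on \cite{S19}. There, an infinite system is controlled by finite ones through two comparisons: ordered gaps stay ordered, and additional particles can only shrink the gaps. Both survive when collisions are supplemented by the force \eqref{eq:V}. The first holds because $f$ is convex, and the second because $f$ is decreasing. For $s=0$, Tsai \cite{Tsai} used this monotonicity to construct the infinite Dyson model.

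We need a quantitative form of these comparisons. Take $n$ consecutive particles from each of two Gibbs states, freeze the rest, and drive both groups by the same Brownian motions. Gap differences of opposite signs cancel each other. New differences are created only by the compression from the frozen particles. This compression has one sign, so its sum over the gaps telescopes to a boundary term, which is $o(n)$ whenever $s>-1$. The energy of interaction with the frozen particles is never estimated.

Deducing an ordering from the cancellation of opposite discrepancies is Liggett's argument for the exclusion process \cite{Liggett}. Funaki and Spohn \cite{FuS} used coupled Langevin dynamics to prove uniqueness of gradient Gibbs measures.

\subsection{Organization of the paper}
Section 2 states the comparison results for finite systems. Section 3 treats stationary Gibbs states, and Section 4 removes the assumption of stationarity. Section 5 is about limits of finite gases. The proofs are collected in Section 6, and two technical lemmas are in the Appendix. Throughout, $x_\pm=\max(\pm x,0)$, the norm in $\ell^1$ is $\|\cdot\|_1$, and $C$ is a constant which may change from line to line.

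\section{Finite Systems: Comparison of Gaps}

\subsection{Competing Brownian particles with Riesz repulsion}
Fix $n\ge3$, $m\in\R$ and $\eps\in(0,1]$. Let $\Phi:\R\to\R$ be convex, with Lipschitz derivative and $\liminf_{|x|\to\infty}\Phi(x)/x^2>0$. On the set $K=\{x_1\le\dots\le x_n,\ \sum x_i=m\}$, define
$$
H(x)=\sum_{i<j}V(x_j-x_i+\eps)+\sum_i\Phi(x_i).
$$
Let $\Pi$ be the orthogonal projection onto $\{\sum x_i=0\}$, and let $B$ be a standard Brownian motion in $\R^n$.

\begin{defn}\label{def:sde}
The {\it finite system} with these parameters is the $K$-valued solution of
$$
\md X=\Pi\bigl(\sqrt2\,\md B-\nabla H(X)\,\md t\bigr)+\sum_{k=1}^{n-1}(e_{k+1}-e_k)\,\md L_k,
$$
where $L_k$ is continuous, nondecreasing, and increases only when the {\it gap} $Z_k=X_{k+1}-X_k$ is zero.
\end{defn}

This is a diffusion with Lipschitz gradient drift and normal reflection in a convex set. It has a unique strong solution \cite{Tanaka}, and the law with density proportional to $e^{-H}$ on $K$ is invariant; see for example \cite{ASZ}. With $L_0=L_n=0$ and $f_\eps=f(\cdot+\eps)$, the gaps satisfy
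\begin{equation}\label{eq:gap}
\begin{split}
\md Z_k={}&\bigl[b_k(Z)-\bigl(\Phi'(X_{k+1})-\Phi'(X_k)\bigr)\bigr]\md t+\sqrt2\,(\md B_{k+1}-\md B_k)\\
&+2\,\md L_k-\md L_{k-1}-\md L_{k+1},
\end{split}
\end{equation}
where, for a configuration $x$ with gaps $z$,
\begin{equation}\label{eq:b}
\begin{split}
b_k(z)=2f_\eps(z_k)&-\sum_{j>k+1}\bigl[f_\eps(x_j-x_{k+1})-f_\eps(x_j-x_k)\bigr]\\
&-\sum_{j<k}\bigl[f_\eps(x_k-x_j)-f_\eps(x_{k+1}-x_j)\bigr].
\end{split}
\end{equation}

For two sequences of gaps $z,\ti z$ and for $k<l$, put
$$
\delta_k=z_k-\ti z_k,\qquad S_{kl}=\sum_{i=k}^l(z_i+\ti z_i),\qquad D_{kl}=(\delta_k\delta_l)_-\,f''(1+S_{kl}).
$$
The function $D_{kl}$ is continuous, and it is bounded because $s+3>2$. It is positive exactly when $\delta_k$ and $\delta_l$ have opposite signs.

\begin{lemma}\label{lem:contr}
Let $X,\ti X$ be finite systems with the same $n,\eps,B$, and with parameters $(\Phi,m)$ and $(\ti\Phi,\ti m)$. Let $F=\Phi'(X_n)-\Phi'(X_1)$, and define $\ti F$ in the same way. Then a.s., for all $T>0$,
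$$
\|Z(T)-\ti Z(T)\|_1+\int_0^T\sum_{k<l}D_{kl}\,\md t\le\|Z(0)-\ti Z(0)\|_1+\int_0^T(F+\ti F)\,\md t.
$$
\end{lemma}

The same computation gives a counterpart of \cite[Lemma 4.1]{S17}. By the {\it $(n,\kappa)$-gas} we mean the law on $\{x_1<\dots<x_n\}$ with energy $\sum_{i<j}V(x_j-x_i)+\frac\kappa2\sum x_i^2$. Here and below, a law {\it with energy} $H$ has density proportional to $e^{-H}$.

\begin{cor}\label{cor:mono}
Let $n\ge\ti n\ge3$ and $\kappa\ge\ti\kappa>0$. Then any vector of $\ti n-1$ consecutive gaps of the $(n,\kappa)$-gas is stochastically smaller than the vector of gaps of the $(\ti n,\ti\kappa)$-gas.
\end{cor}

\subsection{Blocks between frozen particles}
Take $u<v$, a number $m\in(nu,nv)$, and a convex function $\Psi\in C^2[u,v]$. The corresponding {\it block law} $\mu$ is the law on $\{u<x_1<\dots<x_n<v,\ \sum x_i=m\}$ with energy
$$
\sum_{i<j}V(x_j-x_i)+\sum_i\bigl[V(x_i-u)+V(v-x_i)+\Psi(x_i)\bigr].
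$$
Let $r_1=\frac12\E_\mu(x_1-u)$ and $r_2=\frac12\E_\mu(v-x_n)$. Define the {\it load} of the block by
$$
\mathcal L(\mu)=\Psi'(v)-\Psi'(u)+f(r_1)+\frac1{r_1}+f(r_2)+\frac1{r_2}.
$$

\begin{prop}\label{prop:couple}
Any two block laws $\mu,\ti\mu$ with the same $n$ have a coupling such that
$$
\E\sum_{1\le k<l\le n-1}D_{kl}\le\mathcal L(\mu)+\mathcal L(\ti\mu).
$$
\end{prop}

\section{Existence and Uniqueness of Stationary Gibbs States}

A {\it configuration} is a locally finite set $\omega\subset\R$, and $\omega(I)$ is the number of its points in $I$. Weak convergence of laws refers to the vague topology on counting measures. We call $\omega$ {\it tempered} if $\sup_{r\ge1}\omega([-r,r])/r<\infty$. It {\it has density} $\rho$ if both $\omega([0,r])/r$ and $\omega([-r,0])/r$ tend to $\rho$ as $r\to\infty$. A law has density $\rho$ if almost every configuration does.

For a tempered $\omega$ and a bounded open interval $\Lambda$, let
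\begin{equation}\label{eq:H}
H_\Lambda(x)=\sum_{i<j}V(x_j-x_i)+\sum_i\Phi_\Lambda(x_i),\qquad
\Phi_\Lambda''(x)=\sum_{y\in\omega\setminus\Lambda}V''(|x-y|).
\end{equation}
The series converges for all $s>-1$, and it determines $\Phi_\Lambda$ up to an affine function. For $s>0$ the forces are also summable. In that case we take $\Phi_\Lambda'(x)=\sum_{y\in\omega\setminus\Lambda}\partial_xV(|x-y|)$.

\begin{defn}\label{def:gibbs}
Let $P$ be a law on tempered configurations, and let $x_1<\dots<x_n$ be the points in $\Lambda$.

(i) For $s>0$, $P$ is a {\it canonical Gibbs state} if for every $\Lambda$, given $\omega\setminus\Lambda$ and $n$, these points have the law with energy $H_\Lambda$.

(ii) For $s>-1$, $P$ is a {\it weak Gibbs state} if for every $\Lambda$, given $\omega\setminus\Lambda$, $n$ and $m=\sum x_i$, they have the law with energy $H_\Lambda$ on the slice $\{\sum x_i=m\}$.
\end{defn}

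\begin{rmk}
Part (ii) does not depend on the affine part of $\Phi_\Lambda$, and (i) implies (ii). For $s\le0$, one usually writes DLR equations by choosing a way to sum the exterior forces, as in \cite{DHLM}. Whatever the choice, every tempered solution is a weak Gibbs state, so our uniqueness theorem applies to it. Every stationary law with finite intensity is tempered, by the ergodic theorem.
\end{rmk}

\begin{rmk}\label{rmk:cond}
A {\it tail event} is one which is unaffected by changing finitely many points. Conditioning on a tail event preserves DLR equations. Under a stationary tempered law the density exists a.s. It is finite, tail measurable and translation invariant. It suffices to check DLR equations on intervals with rational ends, and stationarity on rational shifts. Hence almost every conditional law of a stationary Gibbs state, given its density, is a stationary Gibbs state of the same type.
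\end{rmk}

Let $P$ be stationary with density $\rho\in(0,\infty)$. Its intensity is then $\rho$. Its {\it Palm measure} $P^0$ satisfies, for $G\ge0$,
\begin{equation}\label{eq:palm}
\E^0G=\frac1\rho\,\E\sum_{x\in\omega\cap(0,1)}G(\omega-x),\qquad
\E G=\rho\,\E^0\int_0^{Z_0}G(\omega-x)\,\md x.
\end{equation}
Here the points under $P^0$ are $\dots<X_{-1}<X_0=0<X_1<\dots$, and $Z_k=X_{k+1}-X_k$. The sequence $(Z_k)_{k\in\mathbb Z}$ is shift invariant with mean $1/\rho$; see \cite[Chapter 1]{BB}. Also, $X_k/k\to1/\rho$ a.s. The law of $(Z_k)$ is the {\it gap law} of $P$. By \eqref{eq:palm}, it determines $P$.

\begin{thm}\label{thm:order}
Let $s>-1$. Let $P,\ti P$ be stationary weak Gibbs states with densities $\rho\ge\ti\rho>0$. Then their gap laws have a shift-invariant coupling with $Z_k\le\ti Z_k$ for all $k$. If $\rho=\ti\rho$, then $P=\ti P$.
\end{thm}

\begin{thm}\label{thm:unique}
Let $s>-1$. For every $\rho>0$ there is exactly one stationary weak Gibbs state $P_\rho$ with density $\rho$. If $s>0$, it is a canonical Gibbs state. The stationary weak Gibbs states are the mixtures of $P_\rho$, $\rho\ge0$, where $P_0$ is the law of the empty configuration.
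\end{thm}

Denote the gap law of $P_\rho$ by $\pi_\rho$. In the coupling of Theorem~\ref{thm:order} we have $\E|Z_k-\ti Z_k|=1/\ti\rho-1/\rho$. Thus $\pi_\rho$ is weakly continuous in $\rho$.

\section{Gibbs States Without the Assumption of Stationarity}

\begin{thm}\label{thm:all}
Let $s>0$. The canonical Gibbs states are exactly the mixtures of $P_\rho$, $\rho\ge0$. In particular, $P_\rho$ is the only canonical Gibbs state with density $\rho$, and it gives probability $0$ or $1$ to every tail event.
\end{thm}

For $s>1$, the potential $W(x,\omega)=\sum_{y\in\omega}V(|x-y|)\in[0,\infty]$ needs no renormalization. Theorem~\ref{thm:gc} refers to the following standard notion, in which temperedness is not assumed.

\begin{defn}\label{def:gc}
A law $P$ is a {\it grand canonical Gibbs state} with {\it activity} $\lambda$ if for every $\Lambda$, given $\omega\setminus\Lambda$, the configuration in $\Lambda$ has density proportional to
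$$
\lambda^n\exp\Bigl(-\sum_{i<j}V(x_j-x_i)-\sum_iW(x_i,\omega\setminus\Lambda)\Bigr)
$$
with respect to the Poisson process of unit intensity on $\Lambda$.
\end{defn}

For $s<0$, translation symmetry is broken at every temperature. Displacement bounds for the periodic gas are due to Pei \cite{Pei}, and the passage from bounded fluctuations to broken symmetry is due to Aizenman, Goldstein and Lebowitz \cite{AGL}. We include a short proof. Theorem~\ref{thm:unique} adds that no other stationary state is available to serve as a fluid phase.

\begin{prop}\label{prop:phase}
Let $-1<s<0$, and let $P$ be a stationary weak Gibbs state with density $1/a>0$. There is a tail measurable function $\varphi$ with values in $\R/a\mathbb Z$, defined $P$-a.s., such that $\varphi(\omega+t)=\varphi(\omega)+t$. Conditioning $P$ on $\varphi\in[0,a/2)$ gives an $a$-periodic weak Gibbs state which is not stationary.
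\end{prop}

\section{Weak Convergence of Finite Gases}

\subsection{The periodic gas}
Let $a=1/\rho$. For $|r|<aN$, put
$$
R_N(r)=\sum_{j\ge1}\bigl[V(jaN+r)+V(jaN-r)-2V(jaN)\bigr],\qquad V_N(r)=V(|r|)+R_N(r).
$$
Then $V_N(r)=V_N(aN-r)$ on $(0,aN)$. Up to a constant, $V_N$ is the usual periodic Riesz potential. The {\it periodic gas} consists of $N$ points in $[-aN/2,aN/2)$ with energy $\sum_{i<j}V_N(x_j-x_i)$. The next theorem is due to Boursier \cite{Boursier} for $0<s<1$, and it is classical for $s=0$.

\begin{thm}\label{thm:per}
For every $s>-1$, the periodic gas converges weakly to $P_\rho$ as $N\to\infty$.
\end{thm}

\subsection{Confined gases}
Now let $-1<s<1$. Let $\omega_N=\{x_1<\dots<x_N\}$ have energy
\begin{equation}\label{eq:conf}
\sum_{i<j}V(x_j-x_i)+N^{1-s}\sum_iU(x_i/N),\qquad U:\R\to(-\infty,\infty].
\end{equation}

\begin{asmp}\label{as}
There is a bounded probability density $\sigma$, supported on a compact interval $\Sigma$, with the following properties. In the interior of $\Sigma$, the function $\sigma$ is positive and continuous, and $U$ is $C^2$. After adding a constant to $U$, the function $\zeta=U+V(|\cdot|)*\sigma$ is nonnegative, vanishes on $\Sigma$, and satisfies $\int e^{-\zeta}<\infty$.
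\end{asmp}

\begin{thm}\label{thm:conf}
Under Assumption~\ref{as}, let $I$ be a compact interval in the interior of $\Sigma$. Let $\tau$ be uniform on $I$ and independent of $\omega_N$. Then the law of $\omega_N-N\tau$ converges weakly to $|I|^{-1}\int_IP_{\sigma(y)}\,\md y$.
\end{thm}

For $0\le s<1$, such averaged limits were previously described as minimizers of a free energy \cite{LS}.

\begin{exm}
Let $\sigma=\rho$ on $\Sigma=[0,1/\rho]$, and let $\zeta=\infty$ outside $\Sigma$. This is the gas on an interval with a uniform neutralizing background. By Theorems~\ref{thm:per} and~\ref{thm:conf}, it has the same stationary limit as the periodic gas.
\end{exm}

\begin{exm}\label{ex:harm}
The potential $U(y)=y^2/2$ satisfies Assumption~\ref{as} with $\sigma(y)=c_1(c_2-y^2)_+^{(1+s)/2}$ for suitable $c_1,c_2>0$; see \cite{Getoor, Agarwal}. By scaling, $U(y)=c^{s+2}y^2/2$ corresponds to the density $c\,\sigma(cy)$.
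\end{exm}

In this example, Corollary~\ref{cor:mono} removes the averaging. Let $y_\alpha$ be the $\alpha$-quantile of $\sigma$.

\begin{thm}\label{thm:harm}
Let $-1<s<1$, $U(y)=y^2/2$, and $k_N/N\to\alpha\in(0,1)$. Then the gaps $(x_{k_N+j+1}-x_{k_N+j})_j$ converge to $\pi_{\sigma(y_\alpha)}$ in finite-dimensional distributions.
\end{thm}

\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:contr}}
The argument is pathwise. The Brownian terms in \eqref{eq:gap} cancel, so $\delta_k=Z_k-\ti Z_k$ is continuous and of finite variation. For such a function, the measure $\md\delta_k$ vanishes on $\{\delta_k=0\}$. Therefore $\md|\delta_k|=\theta_k\,\md\delta_k$ for any Borel choice of signs $\theta_k(t)=\pm1$ with $\theta_k\delta_k=|\delta_k|$. We estimate three contributions to $\sum_k\theta_k\,\md\delta_k$.

\medskip

{\bf Step 1.} {\it Collisions.} Let $M_k=L_k-\ti L_k$. On $\{\delta_k>0\}$ we have $Z_k>0$, so $\md M_k\le0$ there. Similarly, $\md M_k\ge0$ on $\{\delta_k<0\}$. On $\{\delta_k=0\}$, choose $\theta_k$ from the Hahn decomposition of $\md M_k$, so that $\theta_k\,\md M_k=-|\md M_k|$ everywhere. With $\theta_0=\theta_n=0$, the local times contribute
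$$
\sum_k(2\theta_k-\theta_{k-1}-\theta_{k+1})\,\md M_k\le0.
$$

{\bf Step 2.} {\it Pair forces.} Let $J_{kl}=\partial b_k/\partial z_l$. The function $f''$ is positive and decreasing. So for $l>k$, \eqref{eq:b} gives
$$
J_{kl}=\sum_{j>l}\bigl[f_\eps'(x_j-x_k)-f_\eps'(x_j-x_{k+1})\bigr]\ge z_k\,f''(1+x_{l+1}-x_k).
$$
By symmetry, $J_{kl}\ge0$ for $l<k$. Next,
$$
\sum_kb_k(z)=\sum_{j<n}f_\eps(x_n-x_j)+\sum_{j>1}f_\eps(x_j-x_1)
$$
is nonincreasing in every gap. Hence $\sum_kJ_{kl}\le0$ for each $l$.

Let $\bar J$ be the average of $J$ over the segment from $\ti Z$ to $Z$, so that $b(Z)-b(\ti Z)=\bar J\delta$. It has the same sign properties. For $k<l$,
$$
\bar J_{kl}\ge\tfrac12(Z_k+\ti Z_k)f''(1+S_{kl})\ge\tfrac12|\delta_k|f''(1+S_{kl}).
$$
It follows that
$$
\sum_{k,l}\theta_k\bar J_{kl}\delta_l=\sum_l|\delta_l|\sum_k\bar J_{kl}-2\sum_{k,l:\,\theta_k\ne\theta_l}\bar J_{kl}|\delta_l|\le-\sum_{k<l}D_{kl}.
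$$

{\bf Step 3.} {\it External forces.} The numbers $\Phi'(X_{k+1})-\Phi'(X_k)$ are nonnegative, and their sum is $F$. The same holds for the second system. So these terms contribute at most $(F+\ti F)\,\md t$. Add the three bounds and integrate. \qed

\subsection{Proof of Corollary~\ref{cor:mono}}
In a harmonic trap the gaps are independent of $\sum x_i$, so we may fix $m=0$. Take two finite systems with the same $\eps$, each started from its invariant law. Relabel the chosen $\ti n$ particles of the larger one as $1,\dots,\ti n$, and drive them by the Brownian motions of the smaller one. By \eqref{eq:gap} and \eqref{eq:b}, the remaining particles add only nonpositive terms to $\md Z_1,\dots,\md Z_{\ti n-1}$.

Take $\theta_k$ as above, and put $\chi_k=(1+\theta_k)/2$ for $1\le k<\ti n$, with $\chi_0=\chi_{\ti n}=0$. Then $\md(\delta_k)_+=\chi_k\,\md\delta_k$. Each term $(2\chi_k-\chi_{k-1}-\chi_{k+1})\,\md M_k$ is nonpositive. So is each term $\delta_l\sum_k\chi_k\bar J_{kl}$: the sum is nonpositive if $\chi_l=1$, and nonnegative if $\chi_l=0$. Therefore
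$$
\md\sum_k(\delta_k)_+\le\sum_k\chi_k(\ti\kappa\ti Z_k-\kappa Z_k)\,\md t\le-\ti\kappa\sum_k(\delta_k)_+\,\md t.
$$
As $t\to\infty$, any limit point of the joint law is an ordered coupling. Finally, let $\eps\downarrow0$. The invariant laws converge by dominated convergence, and stochastic order is preserved under weak limits. \qed

\subsection{Proof of Proposition~\ref{prop:couple}}
Extend $\Psi$ to $\R$ by its tangent lines at $u$ and $v$. Let $w_\eps=V$ on $[\eps,\infty)$, and continue $w_\eps$ to the left by the second-order Taylor polynomial of $V$ at $\eps$. This function is convex and decreasing, with $w_\eps''(r)=V''(\max(r,\eps))$. As $\eps\downarrow0$, it increases to $V$ on $(0,\infty)$. It increases to $+\infty$ on $(-\infty,0)$, because $f(\eps)\to\infty$. Put
$$
\Phi(x)=w_\eps(x-u)+w_\eps(v-x)+\Psi(x),
$$
and let $\mu_\eps$ be the invariant law from Definition~\ref{def:sde}. As $\eps\downarrow0$, its energy increases a.e. to that of $\mu$. For $\eps=1$ the density has Gaussian tails. By dominated convergence, $\mu_\eps\to\mu$ in total variation, and the first moments converge.

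Since $w_\eps'<0$, we have
$$
\Phi'(x_n)-\Phi'(x_1)\le\Psi'(v)-\Psi'(u)-w_\eps'(x_1-u)-w_\eps'(v-x_n).
$$
The energy remains convex on $K$ when the term $w_\eps(x_1-u)$ is removed. Marginals of log-concave functions are log-concave, by Pr\'ekopa's theorem. So under $\mu_\eps$ the variable $x_1-u$ has density $e^{-w_\eps}q$ with $q$ log-concave, supported on $(-\infty,m/n-u]$. Its mean tends to $2r_1$. Lemma~\ref{lem:wall} with $r=r_1$ gives
$$
\limsup_{\eps\downarrow0}\E_{\mu_\eps}\bigl[-w_\eps'(x_1-u)\bigr]\le f(r_1)+1/r_1.
$$
The right end is treated in the same way. Thus $\limsup_{\eps\downarrow0}\E_{\mu_\eps}F\le\mathcal L(\mu)$.

Now start two finite systems from $\mu_\eps$ and $\ti\mu_\eps$, and drive them by the same $B$. Their joint law at an independent uniform time in $[0,T]$ is a coupling of $\mu_\eps$ and $\ti\mu_\eps$. By Lemma~\ref{lem:contr}, it satisfies
$$
\E\sum_{k<l}D_{kl}\le\frac1T\E\|Z(0)-\ti Z(0)\|_1+\E_{\mu_\eps}F+\E_{\ti\mu_\eps}\ti F.
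$$
Let $T\to\infty$ and then $\eps\downarrow0$, along subsequences. The couplings are tight, and each $D_{kl}$ is bounded and continuous. This proves the claim. \qed

\subsection{Proof of Theorem~\ref{thm:order}}
{\bf Step 1.} {\it Conditional laws under $P^0$.} Let $\mathcal G_n$ be generated by $X_j$ for $j\notin\{1,\dots,n\}$, and by $m=X_1+\dots+X_n$. We claim that, given $\mathcal G_n$, the vector $(X_1,\dots,X_n)$ has the block law $\mu_n$ with
$$
u=X_0,\qquad v=X_{n+1},\qquad\Psi''(x)=\sum_{j\notin\{0,\dots,n+1\}}V''(|x-X_j|).
$$
Let $\Gamma$ be the kernel which resamples these points from $\mu_n$. It is $\mathcal G_n$-measurable and keeps the data in $\mathcal G_n$ fixed. So it suffices to show that $\E^0G=\E^0\Gamma G$ for $G\ge0$.

Under $P$, let $x_1<\dots<x_\nu$ be the points in $(-R,R)$. By \eqref{eq:palm} and monotone convergence,
$$
\rho\,\E^0G=\lim_{R\to\infty}\sum_{i\ge1}\E\bigl[1(i+n+1\le\nu,\ 0<x_i<1)\,G(\omega-x_i)\bigr].
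$$
In the $i$th term, condition on $\nu$, on the sum $x_{i+1}+\dots+x_{i+n}$, and on all points other than these $n$. This determines the indicator and $x_i$. By Definition~\ref{def:gibbs}(ii), the $n$ points then have the block law. So $G$ may be replaced by $\Gamma G$ in every term, which proves the claim.

\medskip

{\bf Step 2.} {\it $\mathcal L(\mu_n)/n\to0$ in probability.} The points to the left of $X_0=0$ contribute
$$
\int_0^{X_{n+1}}\sum_{j\le-1}V''(x-X_j)\,\md x
$$
to $\Psi'(v)-\Psi'(u)$. The integrand does not depend on $n$. It is finite at $x=0$ by temperedness, and it decreases to zero as $x\to\infty$. Since $X_{n+1}/n\to1/\rho$, the integral is a.s. $o(n)$. After shifting the labels by $n+1$, the same argument shows that the points on the right contribute $o(n)$ in probability.

Next, $2r_1=\E^0[Z_0\mid\mathcal G_n]$. For $\eta>0$, the conditional Markov inequality gives
$$
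P^0(2r_1<\eta^2)\le P^0(Z_0\le\eta)+\eta.
$$
The same bound holds for $2r_2=\E^0[Z_n\mid\mathcal G_n]$. Since $Z_0>0$ a.s., the other four terms of the load are tight as $n\to\infty$.

\medskip

{\bf Step 3.} {\it A shift-invariant coupling.} Sample the conditioning data for $P^0$ and $\ti P^0$ independently. Given these data, couple the two blocks so as to minimize $\E\sum_{k<l}D_{kl}$. The cost is bounded and continuous, so a minimizer can be chosen measurably \cite[Corollary 5.22]{Villani}. We obtain a coupling $\gamma_n$ of the two gap laws. For fixed $d\ge1$, Proposition~\ref{prop:couple} and Step 2 give
$$
\E_{\gamma_n}\frac1n\sum_{k=1}^{n-1-d}D_{k,k+d}\le\E\min\Bigl(\sup D_{0d},\ \frac{\mathcal L(\mu_n)+\mathcal L(\ti\mu_n)}n\Bigr)\to0.
$$
Average $\gamma_n$ over the shifts by $1,\dots,n$. These averages are still couplings of the two gap laws, so they are tight. Any limit point $\gamma$ is a shift-invariant coupling with $\E_\gamma D_{0d}=0$ for all $d\ge1$. Hence, $\gamma$-a.s., $\delta_k\delta_l\ge0$ for all $k,l$.

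\medskip

{\bf Step 4.} {\it The sign.} The event $A=\{\delta_k>0\text{ for some }k\}$ is shift invariant, and on it all $\delta_k$ are nonnegative. We also know that $n^{-1}\sum_{k=1}^n\delta_k\to1/\rho-1/\ti\rho$ a.s. By the ergodic theorem,
$$
\E_\gamma[\delta_01_A]=(1/\rho-1/\ti\rho)\,\gamma(A)\le0.
$$
So every $\delta_k$ vanishes a.s. on $A$, which means that $\gamma(A)=0$. If $\rho=\ti\rho$, then $\delta_k\le0$ and $\E_\gamma\delta_k=0$. In this case the gap laws coincide, and $P=\ti P$. \qed

\subsection{Proof of Theorems~\ref{thm:unique} and~\ref{thm:per}}
The periodic gas has intensity at most $\rho$, so its laws are tight. Let $P$ be a limit point. It is also a limit point of the periodic extensions to $\R$, so it is stationary. We show that $P$ is a weak Gibbs state with density $\rho$, and a canonical one if $s>0$. Both theorems then follow from Theorem~\ref{thm:order} and Remark~\ref{rmk:cond}.

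\medskip

{\bf Step 1.} {\it The Gibbs property.} For $|r|\le3aN/4$ we have $|R_N''(r)|\le CN^{-s-2}$ and $|R_N'(r)|\le CN^{-s-1}$. Fix $\Lambda$, and let $n=\omega(\Lambda)$. The conditional energy in $\Lambda$ differs from $H_\Lambda$ by at most $nN$ terms of the form $R_N(x-y)$. On a slice $\{\sum x_i=m\}$, the first-order Taylor terms at the center of $\Lambda$ add up to a constant. So the difference has oscillation at most $CnN^{-s-1}$ there. If $s>0$, its oscillation on all of $\Lambda^n$ is at most $CnN^{-s}$. Since $n$ is tight, Lemma~\ref{lem:closed} applies.

\medskip

{\bf Step 2.} {\it The density.} Under the Palm measure of the periodic extension, the points $0=X_0<\dots<X_{N-1}<aN$ have energy $H=\sum_{i<j}V_N(X_j-X_i)$. For a vector $h$ with $h_0=0$, its Hessian satisfies
$$
H''(h,h)\ge\sum_{i<j}V''(X_j-X_i)(h_j-h_i)^2.
$$
In particular, $X_j-X_i$ is a positive log-concave variable with mean $a(j-i)$. Its $p$th moment is therefore at most $C_p(j-i)^p$.

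For a linear functional $\ell$, the Brascamp--Lieb inequality \cite{BL} states that $\Var\ell(X)\le\E\sup_h\ell(h)^2/H''(h,h)$. Together with the Cauchy--Schwarz inequality, it gives, uniformly in $N$,
\begin{equation}\label{eq:BL}
\Var\sum_{i<j}c_{ij}(X_j-X_i)\le\sum_{i<j}c_{ij}^2\,\E^0\frac1{V''(X_j-X_i)}\le C\sum_{i<j}c_{ij}^2(j-i)^{s+2}.
\end{equation}
Using only neighboring pairs, we get $\Var X_n\le Cn$. Let $x_n$ be the $n$th point to the right of the origin. By \eqref{eq:palm}, for $n<N$,
$$
\E|x_n-an|\le\rho\,\E^0\bigl[Z_0(|X_n-an|+Z_0)\bigr]\le C\sqrt n.
$$
By Fatou's lemma this bound also holds under $P$. So the density under $P$, which exists a.s., equals $\rho$. \qed

\subsection{Proof of Theorem~\ref{thm:all}}
We show that a canonical Gibbs state $P$ is stationary, using the two opposite deformations of Fr\"ohlich and Pfister \cite{FP}. Theorem~\ref{thm:unique} then gives the classification. If $A$ is a tail event with $P_\rho(A)>0$, it follows that $P_\rho(\cdot\mid A)=P_\rho$, and so $P_\rho(A)=1$.

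Fix $t\in\R$ and a tempered $\omega$. Constants may depend on both. Let $\Lambda=(-2R,2R)$ and $n=\omega(\Lambda)\le CR$; we may assume $n\ge1$. Let $\mu$ be the law with energy $H_\Lambda$, and let $p$ be its density. Up to a constant, $H_\Lambda=H_0+H_1$. Here $H_0\ge0$ is the sum of $V$ over the pairs with one point in $\Lambda$ and the other in $[-4R,4R]$, and
$$
H_1=\sum_i\ \sum_{y\in\omega,\,|y|>4R}\bigl[V(|x_i-y|)-V(|y|)\bigr].
$$
By temperedness, $|H_1|\le CR^{2-s}$ and $|\partial_i^2H_1|\le CR^{-s-1}$.

\medskip

{\bf Step 1.} {\it An energy bound.} Cut $[-R,R]$ into $2n$ equal intervals, and put $x_i$ in the $2i$th one. These configurations have volume $(R/n)^n$. On them,
$$
H_0+H_1\le CR\sum_{k\le n}k^{-s}+CR^{2-s}=o(R^2).
$$
All ordered configurations in $\Lambda$ have volume $(4R)^n/n!\le(4eR/n)^n$. So for every $\eta>0$,
\begin{equation}\label{eq:H0}
\mu(H_0>\eta R^2)\le(4e)^n\exp\bigl(o(R^2)-\eta R^2\bigr)\to0,\qquad R\to\infty.
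\end{equation}

{\bf Step 2.} {\it The deformations.} Take a smooth $\psi$, equal to $1$ on $[-1,1]$ and with support in $(-2,2)$. For large $R$, the maps $T_\pm x=x\pm t\psi(x/R)$ are increasing diffeomorphisms of $\Lambda$ which fix its complement. Let $p_\pm(x)=p(T_\pm x)\prod_iT_\pm'(x_i)$. This is the density of $T_\pm^{-1}x$ under $\mu$.

The maps $T_\pm$ turn a distance $r$ into $r(1\pm\vartheta)$, with $|\vartheta|\le C/R$. By homogeneity,
$$
V(r(1+\vartheta))+V(r(1-\vartheta))-2V(r)\le CR^{-2}V(r).
$$
The corresponding second difference of $H_1$ is at most $CR^{-s}$, and $T_+'T_-'\ge1-CR^{-2}$. Therefore
$$
\log\frac{p_+p_-}{p^2}\ge-C\bigl(R^{-2}H_0+R^{-s}+R^{-1}\bigr).
$$
By \eqref{eq:H0}, $\int\sqrt{p_+p_-}\to1$. Hence $\int|p_+-p_-|\to0$.

Integrate over $\omega$ with respect to $P$. By the DLR equations and dominated convergence, the total variation distance between the laws of $T_+^{-1}\omega$ and $T_-^{-1}\omega$ tends to zero. On a fixed bounded interval, these configurations equal $\omega-t$ and $\omega+t$ for large $R$. So $\omega-t$ and $\omega+t$ have the same law. Since $t$ is arbitrary, $P$ is stationary. \qed

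\subsection{Proof of Theorem~\ref{thm:gc}}
Existence is classical \cite{Ruelle}. Every grand canonical Gibbs state $P$ satisfies the Georgii--Nguyen--Zessin identity \cite{NZ}: for $G\ge0$,
\begin{equation}\label{eq:GNZ}
\E\sum_{x\in\omega}G(x,\omega\setminus\{x\})=\lambda\int\E\bigl[G(x,\omega)e^{-W(x,\omega)}\bigr]\md x.
\end{equation}
Since $W\ge0$, iteration bounds the $k$th factorial moment of $\omega(I)$ by $(\lambda|I|)^k$. Thus $\E2^{\omega(I)}\le e^{\lambda|I|}$, and $P$ is tempered by the Borel--Cantelli lemma. So $P$ is a canonical Gibbs state. By Theorem~\ref{thm:all} and Remark~\ref{rmk:cond}, it is a mixture of those $P_\rho$ which are grand canonical with activity $\lambda$. It remains to show that there is at most one such $\rho$.

The value $\rho=0$ contradicts \eqref{eq:GNZ}. For $\rho>0$, \eqref{eq:GNZ} gives $\rho=\lambda\E e^{-W(0,\omega)}$. By \eqref{eq:palm}, this means that
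$$
\frac1\lambda=\E_{\pi_\rho}\Theta(Z),\qquad
\Theta(Z)=\int_0^{Z_0}\exp\Bigl(-\sum_{j\le0}V(x-X_j)-\sum_{j\ge1}V(X_j-x)\Bigr)\md x.
$$
The integrand is a.s. positive. It is nondecreasing in every gap, because $V$ is decreasing. So $Z\le\ti Z$ implies $\Theta(Z)\le\Theta(\ti Z)$, with strict inequality if $Z_0<\ti Z_0$.

Let $\rho>\ti\rho$, and take the coupling from Theorem~\ref{thm:order}. The means of $Z_0$ and $\ti Z_0$ differ, so $Z_0<\ti Z_0$ with positive probability. Hence $\E_{\pi_\rho}\Theta<\E_{\pi_{\ti\rho}}\Theta$, and the two densities cannot have the same activity. \qed

\subsection{Proof of Proposition~\ref{prop:phase}}
By Theorems~\ref{thm:unique} and~\ref{thm:per}, $P$ is the limit of the periodic gas. Put
$$
A_j=2^{-j}\sum_{2^j\le i<2^{j+1}}(X_i-ai).
$$
Up to a constant, $A_{j+1}-A_j$ is the average of $X_k-X_i$ over $2^{2j+1}$ pairs with $0<k-i<2^{j+2}$. For the periodic gas it has mean zero, and \eqref{eq:BL} gives $\E^0(A_{j+1}-A_j)^2\le C2^{js}$. By \eqref{eq:palm} and Fatou's lemma, this also holds under $P^0$. Since $s<0$, the sequence $A_j$ converges $P^0$-a.s.

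Now list the points of $\omega$ to the right of any location as $x_1<x_2<\dots$, and define
$$
\varphi(\omega)=\lim_{j\to\infty}2^{-j}\sum_{2^j\le i<2^{j+1}}(x_i-ai)\pmod a.
$$
The limit exists $P$-a.s. Shifting the labels by one changes it by $\lim2^{-j}(x_{2^{j+1}}-x_{2^j})=a$. So $\varphi$ does not depend on the location, is tail measurable, and satisfies $\varphi(\omega+t)=\varphi(\omega)+t$. By stationarity it is uniformly distributed. The last assertion follows from Remark~\ref{rmk:cond}. \qed

\subsection{Proof of Theorem~\ref{thm:conf}}
{\bf Step 1.} {\it A discrepancy bound.} Differentiating twice and using $f(\infty)=0$, we find that, up to a constant,
$$
V(r)=V_0(r)-\int_1^\infty V''(\ell)\min(r,\ell)\,\md\ell,\qquad V_0(r)=\int_0^1V''(\ell)(\ell-r)_+\,\md\ell.
$$
The function $V_0$ is nonnegative and vanishes for $r\ge1$. It is integrable because $s<1$. The measure $\nu=\omega_N-\sigma(x/N)\,\md x$ has total mass zero, so
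$$
\int\nu([x,x+\ell))^2\,\md x=-\iint\min(|x-y|,\ell)\,\nu(\md x)\nu(\md y).
$$
Therefore, after subtracting a constant, the energy \eqref{eq:conf} equals
$$
Q+\sum_{i<j}V_0(x_j-x_i)+N^{1-s}\sum_i\zeta(x_i/N)+O(N),
$$
where
$$
Q=\frac12\int_1^\infty V''(\ell)\int\nu([x,x+\ell))^2\,\md x\,\md\ell.
$$
The term $O(N)$ is the $V_0$-interaction with $\sigma(x/N)\,\md x$, and it is bounded uniformly over configurations.

Cut $N\Sigma$ into $3N$ intervals of mass $1/3$ for $\sigma(x/N)\,\md x$. Their lengths are bounded below. Put $x_i$ in the interval with number $3i-1$. Then $|\nu([x,x+\ell))|\le2$, and this quantity vanishes unless $x$ or $x+\ell$ is in $N\Sigma$. These configurations have energy at most $CN$, so the partition function is at least $e^{-CN}$. Consequently,
$$
\E e^Q\le\frac{e^{CN}}{N!}\Bigl(N\int e^{-\zeta}\Bigr)^N\le e^{CN}.
$$
By Jensen's inequality,
\begin{equation}\label{eq:Q}
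\E Q\le CN.
\end{equation}

{\bf Step 2.} {\it The limit.} The intensity of $\omega_N-N\tau$ is at most $1/|I|$. Let $(\tau,\omega)$ be a limit point in law of $(\tau,\omega_N-N\tau)$. A fixed translation moves $\tau$ by $O(1/N)$, so $\omega$ is stationary. Given $\tau$, the external potential has second derivative $O(N^{-1-s})$ on any fixed $\Lambda$. By Lemma~\ref{lem:closed}, the law of $\omega$ is a weak Gibbs state.

By \eqref{eq:Q} and Fatou's lemma,
$$
\E\int_1^\infty V''(\ell)\bigl(\omega([0,\ell))-\sigma(\tau)\ell\bigr)^2\md\ell<\infty.
$$
But $\int_1^\infty\ell^2V''(\ell)\,\md\ell=\infty$. So the density of $\omega$ equals $\sigma(\tau)$ a.s., and Theorem~\ref{thm:unique} identifies the law of $\omega$. \qed

\subsection{Proof of Theorem~\ref{thm:harm}}
Let $G$ be a continuous function of finitely many gaps, with values in $[0,1]$. Write $G_k$ for its value at the gaps $(x_{k+j+1}-x_{k+j})_j$, and set $G_k=0$ if some of them are missing.

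\medskip

{\bf Step 1.} {\it Averages over ranks.} We claim that under Assumption~\ref{as}, for $0<\alpha_1<\alpha_2<1$,
\begin{equation}\label{eq:rank}
\frac1N\sum_{\alpha_1N\le k\le\alpha_2N}\E G_k\to\int_{y_{\alpha_1}}^{y_{\alpha_2}}\sigma(y)\,\pi_{\sigma(y)}(G)\,\md y.
\end{equation}
Let $\widehat\omega_N=N^{-1}\sum\delta_{x_i/N}$. After a change of variables, \eqref{eq:Q} reads
$$
\E\int_{1/N}^\infty V''(\ell)\int(\widehat\omega_N-\sigma)([y,y+\ell))^2\,\md y\,\md\ell\le CN^{s-1}.
$$
Hence $\widehat\omega_N$ converges weakly to $\sigma$, in probability.

Take a compact interval $I\subset(y_{\alpha_1},y_{\alpha_2})$. Theorem~\ref{thm:conf}, \eqref{eq:palm} and Fatou's lemma give
$$
\liminf_{N\to\infty}\frac1N\E\sum_{k:\,x_k\in NI+(0,1)}G_k\ge\int_I\sigma(y)\,\pi_{\sigma(y)}(G)\,\md y.
$$
With probability tending to one, all ranks in this sum lie in $[\alpha_1N,\alpha_2N]$. Enlarging $I$ gives the lower bound in \eqref{eq:rank}. The same bound for $1-G$ gives the upper bound.

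\medskip

{\bf Step 2.} {\it Adding and removing particles.} Now let $G$ be nondecreasing, and fix a small $\eta>0$. Our gas is the $(N,\kappa)$-gas with $\kappa=N^{-1-s}$. Consider also the $(N^\pm,\kappa^\pm)$-gases, where
$$
N^\pm=N\pm\lfloor\eta N\rfloor,\qquad\kappa^\pm=\bigl((1\pm2\eta)/N^\pm\bigr)^{1+s}.
$$
Then $\kappa^-\le\kappa\le\kappa^+$. By Corollary~\ref{cor:mono}, for large $N$ and all integers $0\le j\le\eta N$,
$$
\E^+G_{k_N+j}\le\E G_{k_N}\le\E^-G_{k_N-j}.
$$
The two auxiliary gases have the form \eqref{eq:conf} with $U(y)=(1\pm2\eta)^{1+s}y^2/2$. Average over $j$ and apply \eqref{eq:rank} to each of them. Both bounds converge to averages of $\pi_\rho(G)$. By Example~\ref{ex:harm}, the densities $\rho$ in these averages tend uniformly to $\sigma(y_\alpha)$ as $\eta\downarrow0$. Since $\pi_\rho$ is continuous in $\rho$, we get $\E G_{k_N}\to\pi_{\sigma(y_\alpha)}(G)$. Bounded continuous nondecreasing functions determine weak convergence, so the proof is complete. \qed

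\section{Appendix: Technical Lemmata}

\begin{lemma}\label{lem:wall}
Let $w\in C^1(\R)$ be convex and decreasing. Let $\xi$ have density $p=e^{-w}q$, where $q$ is log-concave, positive on a half-line $(-\infty,b)$, and zero on $(b,\infty)$. Then for $r<\E\xi$,
$$
\E[-w'(\xi)]\le-w'(r)+\frac1{\E\xi-r}.
$$
\end{lemma}

\begin{proof}
Write $p=e^{-g}$ on $(-\infty,b)$, and let $g'$ be the right derivative. Both $g$ and $g-w$ are convex. Put $h=p(r)/\PP(\xi>r)$. Integrating $p(r+y)\le p(r)e^{-g'(r)y}$ over $y>0$, we get $g'(r)\le h$. So for $x<r$,
$$
w'(r)-w'(x)\le g'(r)-g'(x)\le h-g'(x).
$$
For $x\ge r$ the left side is nonpositive. Therefore
$$
\E[w'(r)-w'(\xi)]\le h\,\PP(\xi<r)+p(r)=h.
$$
The tail of a log-concave density is log-concave, so $\PP(\xi>r+y)\le e^{-hy}$ for $y\ge0$. Hence $\E\xi-r\le1/h$.
\end{proof}

Let $\Gamma_\Lambda$ be the kernel which resamples the points in $\Lambda$ according to part (i) or part (ii) of Definition~\ref{def:gibbs}. The same formulas define it for counting measures with multiple points. The DLR equations say that $P\Gamma_\Lambda=P$. If two energies differ by a function with oscillation $\eta$, then the corresponding laws are within $e^\eta-1$ in total variation. This is how the last hypothesis below is checked in Section 6.

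\begin{lemma}\label{lem:closed}
Let $P_N$ be laws of finite configurations, with intensity measures bounded by a fixed multiple of Lebesgue measure. Suppose that $P_N$ converges weakly to a stationary law $P$, and that $P_N\Gamma_\Lambda-P_N\to0$ in total variation for every $\Lambda$. Then $P$ is a Gibbs state of the corresponding type.
\end{lemma}

\begin{proof}
The law $P$ has finite intensity. So it is tempered, and a.s. it has no point at any given location. Define $\Gamma^R_\Lambda$ by keeping only the exterior points with $|y|<R$ in \eqref{eq:H}.

Let $G$ be bounded and continuous. Then $\Gamma^R_\Lambda G$ is continuous at every counting measure with no points in $\partial\Lambda\cup\{\pm R\}$. Indeed, near such a measure $n$ is constant, while $m$ and the retained exterior points vary continuously. The Boltzmann weight is locally uniformly bounded and has a positive integral, so dominated convergence applies. It follows that $P_N(\Gamma^R_\Lambda G)\to P(\Gamma^R_\Lambda G)$.

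For large $R$, the discarded energy has oscillation at most
$$
C\,\omega(\Lambda)\sum_{y\in\omega,\,|y|\ge R}|y|^{-\gamma},
$$
where $\gamma=s+1$ in case (i) and $\gamma=s+2$ in case (ii). In both cases $\gamma>1$. So this bound tends to zero in probability as $R\to\infty$, uniformly over $P$ and all $P_N$. Hence
$$
P(\Gamma_\Lambda G)=\lim_NP_N(\Gamma_\Lambda G)=\lim_NP_N(G)=P(G).
$$
Finally, $\Gamma_\Lambda$ a.s. produces distinct points in $\Lambda$, so $P$ has no multiple points.
\end{proof}

\end{document}
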